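\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{a4wide}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\Hbar}{\overline{\mathcal{H}}}
\newcommand{\Mgn}{\mathcal{M}_{g,n}}
\newcommand{\Mgnbar}{\overline{\mathcal{M}}_{g,n}}
\newcommand{\DR}{\operatorname{DR}}
\DeclareMathOperator{\mult}{mult}
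\DeclareMathOperator{\Sym}{Sym}

\title{A smooth modular compactification of double ramification loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A double ramification locus parametrizes smooth pointed curves carrying a rational function with prescribed zeros and poles. We show that every such locus is the complement of a normal crossing divisor in a smooth and proper Deligne--Mumford stack, which is modular and has a projective coarse space. This solves a problem posed by Benirschke and resolves the singularities of the closure of the locus in the moduli space of stable curves.

The points of the compactification are finite covers of nodal curves whose branch points may collide as long as no singularity appears. The same construction gives a modular desingularization of the main component of the space of stable maps to any smooth projective curve, in every genus and degree.
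\end{abstract}

\maketitle

\section{Introduction}

We work over $\CC$. Let $2g-2+n>0$ and let $\mu=(\mu_1,\ldots,\mu_n)$ be a non-zero vector of integers with sum zero. The {\em double ramification locus} is the closed substack
\[
\DR_g(\mu):=\Big\{(X,x_1,\ldots,x_n)\,:\,\calO_X\Big(\sum_{i=1}^n\mu_ix_i\Big)\simeq\calO_X\Big\}\subseteq\Mgn .
\]
It is the case $k=0$ of the strata of $k$-differentials. For $k\geq 1$ these strata have smooth modular compactifications with normal crossing boundary, the spaces of multi-scale differentials of \cite{BCGGM,CMZ}.

For $k=0$ much attention has gone to extending the cycle class of $\DR_g(\mu)$, by relative stable maps \cite{Li} or by the Abel--Jacobi map \cite{Holmes,MW}. This led to the proof of Pixton's formula \cite{JPPZ}. The proper spaces used there carry virtual classes, and in general they have components lying entirely over the boundary. The actual closure of $\DR_g(\mu)$ in $\Mgnbar$ was studied by Benirschke \cite{Ben} through exact differentials. He asked for a smooth modular compactification of $\DR_g(\mu)$ different from the normalized stack of admissible covers.

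Admissible covers \cite{HM,ACV} compactify the locus where the ramification profile is constant, and so does the construction by multi-scale differentials in \cite{BDG}. On $\DR_g(\mu)$ the profile is not constant, since critical points and critical values can collide while the curve stays smooth. The stack of admissible covers treats each such collision as a degeneration. As a result it has boundary divisors, and even exceptional divisors, lying over $\DR_g(\mu)$ itself. Deopurkar's weighted admissible covers \cite{Deo} allow collisions up to a chosen multiplicity. They then also admit arbitrary singularities of that multiplicity, and the resulting spaces can be singular and reducible.

We decide which collisions to allow by looking at the topology of the cover, with no bound on their multiplicity. We first introduce the notions needed to state the result.

\subsection*{Two moduli problems}
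We treat two situations together. In both we are given a smooth connected projective curve $Y$ of genus $h$, distinct points $y_1,\ldots,y_m\in Y$, and a degree $d\geq1$. We are also given disjoint subsets $I_1,\ldots,I_m$ of $\{1,\ldots,n\}$ and positive integers $a_i$ with $\sum_{i\in I_j}a_i=d$ for each $j$. We consider maps $f:X\to Y$ of degree $d$ from smooth connected $n$-pointed curves of genus $g$ such that
\begin{equation}\label{eq:fibers}
f^*(y_j)=\sum_{i\in I_j}a_ix_i\qquad\text{for } j=1,\ldots,m.
\end{equation}
The remaining marked points are called {\em free}.
\begin{itemize}
\item In the {\em parametrized case}, $\calH$ is the stack of these maps. For $m=0$ it is $\Mgn(Y,d)$.
\item In the {\em rubber case}, $(Y,y_1,y_2)=(\PP^1,0,\infty)$ and the maps are taken up to scaling. The sets $I_1$ and $I_2$ index the positive and the negative entries of $\mu$, and $a_i=|\mu_i|$. Then $\calH=\DR_g(\mu)$.
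\end{itemize}

\subsection*{Minimal covers}
A {\em target} is a balanced twisted curve $\calP$ of genus $h$ in the sense of \cite{ACV}, with stack structure only at the nodes and with distinct smooth marked points, again called $y_j$. We write $P$ for its coarse space. In the parametrized case a target also comes with a map $q:P\to Y$ which respects the points $y_j$, is an isomorphism on one component, and contracts all others. The {\em root} of the target is this distinguished component in the parametrized case, and the point $\infty$ in the rubber case.

Every node $e$ separates $P$. The side not containing the root is a tree of rational curves. We denote it by $P_e$ and call it the {\em tail} at $e$.

\begin{definition}\label{def:prestable}
A {\em prestable cover} is a finite flat morphism $f:\calX\to\calP$ of degree $d$ from a connected curve of genus $g$ to a target, together with marked points $x_1,\ldots,x_n$, satisfying the following.
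\begin{enumerate}
\item ({\bf Admissibility at nodes}) The map $f$ is \'etale over the nodes of $\calP$, and the stabilizer of each node acts faithfully on its fiber.
\item ({\bf Smoothness elsewhere}) The curve $\calX$ is smooth over the smooth locus of $\calP$.
\item ({\bf Prescribed fibers}) The $x_i$ are distinct smooth points, and \eqref{eq:fibers} holds.
\end{enumerate}
Families are defined in the same way over a family of targets, with \eqref{eq:fibers} read as an equality of relative Cartier divisors.
\end{definition}

The coarse space $X$ of $\calX$ is a nodal curve. Let $R$ be the divisor of zeros of
\[
df:\ f^*\omega_{\calP}\Big(\sum_j y_j\Big)\longrightarrow\omega_{\calX}\Big(\sum_i x_i\Big),
\]
and set $B:=f_*R$. Thus $R$ consists of the free marked points and of the ramification away from the nodes and the prescribed fibers. The divisor $B$ avoids the nodes and the points $y_j$, and its degree is
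\[
b:=2g-2+n-d(2h-2+m).
\]
We do not require $B$ to be reduced. The {\em special points} of $P$ are the nodes, the points $y_j$ and the points in the support of $B$.

\begin{definition}\label{def:minimal}
A tail $P_e$ is {\em polynomial} if it contains no point $y_j$ and every connected component of its preimage in $X$ has arithmetic genus zero, exactly one point over $e$, and at most one marked point.

A prestable cover is {\em rigid} if every component of $P$, except the root in the parametrized case, contains at least three distinct special points. It is {\em minimal} if it is rigid and has no polynomial tail.
\end{definition}

Over an irreducible polynomial tail the cover is a disjoint union of polynomials with their poles over the node, which explains the name. Let $\Hbar$ be the stack of minimal covers.

\begin{mainthm}
In both the rubber and the parametrized case the following hold.
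\begin{enumerate}
\item The stack $\Hbar$ is a smooth and proper Deligne--Mumford stack with projective coarse moduli space.
\item It contains $\calH$ as a dense open substack. The complement is a normal crossing divisor, whose local branches at a minimal cover correspond to the nodes of the target.
\item In the rubber case, stabilizing the source defines a morphism $\Hbar\to\Mgnbar$. Its image is the closure of $\DR_g(\mu)$, and it is an isomorphism over $\DR_g(\mu)$.
\item In the parametrized case with $m=0$, stabilizing $X\to Y$ defines a morphism $\Hbar\to\Mgnbar(Y,d)$. Its image is the closure of $\Mgn(Y,d)$, and it is an isomorphism over $\Mgn(Y,d)$.
\end{enumerate}
\end{mainthm}

For maps to $\PP^r$, the main component of the space of stable maps has been desingularized in genus one \cite{VZ,RSW} and in genus two \cite{HLN,BC}. Part (4) does this in every genus for $r=1$.

\begin{remark}({\em Related constructions})
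The idea of compactifying by contracting a class of subcurves that behaves well under specialization comes from Hassett \cite{Has} and from Smyth's extremal assignments \cite{Smyth}. Over a discrete valuation ring, minimal semistable models of a finite morphism were studied by Liu \cite{Liu}. Our proof uses the properness of twisted admissible covers \cite{ACV} and the algebraicity of Deopurkar's big Hurwitz stack \cite{Deo}. What is new is the moduli problem of Definition~\ref{def:minimal} and the properties listed in the theorem.
\end{remark}

\begin{remark}({\em Limits of the method})
Smoothness rests on the fact that the normal sheaf of a finite separable map of curves has finite support. The argument therefore says nothing about targets of higher dimension, or about loci where several rational functions are prescribed at once.
\end{remark}

\subsection*{Potential applications}
Since the open part of $\Hbar$ is all of $\DR_g(\mu)$, the weight spectral sequence of the boundary computes the mixed Hodge structure of $\DR_g(\mu)$. In particular the boundary complex computes its top weight cohomology. In the parametrized case, integration against the fundamental class of $\Hbar$ defines reduced Gromov--Witten invariants of curves on a smooth space in every genus.

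\subsection*{Outline of the proof}
In Section~\ref{sec:def} we show that prestable covers are smooth over the stack of targets, which gives all local statements. In Section~\ref{sec:contr} we contract polynomial tails in families. We also show that a one-parameter family of minimal covers is recovered from its admissible limit by this contraction. In Section~\ref{sec:ample} we construct a line bundle that is nef and big on every subvariety. Section~\ref{sec:proof} combines these steps. We then compare $\Hbar$ with admissible covers in Section~\ref{sec:adm} and give examples in Section~\ref{sec:ex}.

\section{Prestable covers and their deformations}\label{sec:def}

\subsection*{The stack of targets}
Let $\mathfrak T$ be the stack of targets. It is a smooth algebraic stack. The singular targets form a normal crossing divisor with one local branch for each node, cut out by the smoothing parameter of the twisted node. For twisted curves this is proved in \cite{Ol}. In the parametrized case the coarse targets are Fulton--MacPherson degenerations of $Y$, see \cite{KKO}, and by \cite{Ol} the twisting amounts to taking roots of their smoothing parameters.

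\subsection*{The stack of prestable covers}
We use the following form of \cite[Theorem A]{Deo}. Consider finite flat covers of degree $d$ of twisted curves that are \'etale over the nodes and the generic points, with faithful action at the nodes. They form an algebraic stack locally of finite type. The morphism sending a cover to the coarse target with its branch divisor is proper.

Let $\mathfrak C$ be the stack of prestable covers.

\begin{lemma}\label{lm:alg}
The stack $\mathfrak C$ is algebraic and locally of finite type. The rigid covers form an open substack, which is Deligne--Mumford and of finite type. For a given coarse target and a given divisor $B$ there are only finitely many prestable covers.
\end{lemma}

\begin{proof}
We obtain $\mathfrak C$ from Deopurkar's stack by adding the sections $x_i,y_j$ and, in the parametrized case, the map $q$. We then impose open conditions and the closed condition \eqref{eq:fibers}. This proves the first claim.

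The orders of the stabilizers of $\calP$ divide $d!$. A prestable cover is \'etale away from $B$ and the $y_j$, and it is determined by its monodromy there. The free marked points lie over $B$. This proves the last claim.

Rigidity is open, because distinct special points stay distinct, and smoothing a node between two components with at least three special points gives another such component. A rigid cover has a bounded number of target components, so finite type follows from the properness of the branch morphism. Finally, for a rigid cover the coarse target with its divisor $B$ has finitely many automorphisms. The groups of automorphisms of $\calP$ over $P$ and of $\calX$ over $\calP$ are finite as well. As we are in characteristic zero, the stack is Deligne--Mumford.
\end{proof}

\begin{proposition}\label{prop:smooth}
The forgetful morphism $\mathfrak C\to\mathfrak T$ is smooth of relative dimension $b$.
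\end{proposition}

\begin{proof}
Let $A'\to A$ be a small extension of Artin local $\CC$-algebras with kernel $J$. Suppose we are given a prestable cover over $A$ and a lift of its target to $A'$. We must lift the cover. Over the open set where $f$ is \'etale and there are no marked points, it lifts uniquely.

Let $p$ be a smooth point of $P$. Choose a small affine neighborhood $U$ of $p$ and an \'etale coordinate $z$ on the lift of $U$. If $p=y_j$, we take $z$ to vanish along $y_j$. The curve $f^{-1}(U)$ is smooth and affine, so it lifts together with its marked points. If $p$ is not one of the $y_j$, we lift the function $z\circ f$ arbitrarily. If $p=y_j$, then after shrinking $U$ we have
\[
z\circ f=u\prod_{i\in I_j}w_i^{a_i},
\]
where $u$ is a unit and $w_i$ is an equation of $x_i$. We lift $u$, and we lift the $w_i$ to equations of the lifted marked points. In both cases we obtain a map to the lift of $U$, because $z$ is \'etale. It is finite and flat, since this can be checked on the closed fiber. Thus lifts exist locally on $P$.

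On the closed fiber we have the exact sequence
\[
0\to\omega_{\calX}\Big(\sum_i x_i\Big)^{\vee}\to f^*\omega_{\calP}\Big(\sum_j y_j\Big)^{\vee}\to N\to0,
\]
where $N$ is a line bundle on the finite scheme $R$. For a fixed local lift of the pointed source, two lifts of $f$ satisfying \eqref{eq:fibers} differ by a section of the middle term tensored with $J$. Automorphisms of the lifted source act through the first term. Hence local lifts have no non-trivial automorphisms, and their isomorphism classes form a torsor under $f_*N\otimes J$. This sheaf has finite support, so the torsor has a global section. The relative dimension is $h^0(N)=b$.
\end{proof}

Let $\calH^\circ\subseteq\calH$ be the open substack where $B$ is reduced.

\begin{lemma}\label{lm:dense}
The stack $\mathfrak C$ is smooth, and the covers with singular target form a normal crossing divisor with complement $\calH$. Moreover $\calH^\circ$ is dense in $\mathfrak C$.
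\end{lemma}

\begin{proof}
A prestable cover with smooth target has smooth source, so it is an object of $\calH$. To see this in families in the rubber case, note that a smooth target over $S$ has the form $\PP(\calO_S\oplus\mathcal L)$. A map to it satisfying \eqref{eq:fibers} is the same as an isomorphism between $\calO_X(\sum\mu_ix_i)$ and the pullback of $\mathcal L$. The first assertion now follows from Proposition~\ref{prop:smooth}.

The stack of targets equipped with a divisor of degree $b$ in their smooth locus is also smooth of relative dimension $b$ over $\mathfrak T$. By Lemma~\ref{lm:alg} the map from $\mathfrak C$ to it is quasi-finite. For dimension reasons, no component of $\mathfrak C$ maps into the locus of non-reduced divisors.
\end{proof}

\section{Contracting polynomial tails}\label{sec:contr}

Let $P_e$ be a polynomial tail of a prestable cover. Each connected component of its preimage is a tree of rational curves attached to the rest of $X$ at a single point. We can therefore delete $P_e$ and its preimage and forget the stack structure at $e$. A marked point on a deleted tree is moved to the point of attachment. The result is again a prestable cover, and we say that it is obtained by {\em contracting} $P_e$.

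A deleted tree of degree $a$ with $\varepsilon\in\{0,1\}$ marked points carries a part of $R$ of degree $a-1+\varepsilon$. This is also the multiplicity of the new divisor $R$ at the point of attachment. Hence the new divisor $B$ is the image of the old one.

\begin{lemma}\label{lm:tails}
Let $P_{e'}\subsetneq P_e$ be tails of a prestable cover.
\begin{enumerate}
\item If $P_e$ is polynomial, then so is $P_{e'}$.
\item If $P_{e'}$ is polynomial, then contracting it does not change whether $P_e$ is polynomial.
\item In a family over a connected base along which a node persists, the tail at this node is polynomial either in all fibers or in none.
\end{enumerate}
In particular, minimality is an open condition.
\end{lemma}

\begin{proof}
(1) Let $Z'$ be a connected component of $f^{-1}(P_{e'})$, and let $Z$ be the connected component of $f^{-1}(P_e)$ containing it. Since $Z$ is a tree of rational curves with at most one marked point, so is $Z'$.

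Let $Q$ be the closure of $P_e\setminus P_{e'}$. Every connected component of $Z\cap f^{-1}(Q)$ surjects onto $Q$, so it contains the unique point of $Z$ over $e$. Thus $Z\cap f^{-1}(Q)$ is connected. It meets $Z'$ in all points of $Z'$ over $e'$. Two such points would give a cycle in the dual graph of $Z$, so there is exactly one.

(2) The contraction removes trees of rational curves, each attached at one point, from $f^{-1}(P_e)$. This does not change the connected components, their genera, their marked points or their points over $e$.

(3) The preimages of the tail form a proper flat family of nodal curves. The marked points and the points over the node form \'etale multisections. So all invariants in Definition~\ref{def:minimal} are locally constant.

Every node of a nearby fiber specializes to a node of the given fiber. The last assertion therefore follows from (3) and Lemma~\ref{lm:alg}.
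\end{proof}

Any two tails are nested or disjoint. In particular the maximal polynomial tails are pairwise disjoint.

\begin{proposition}\label{prop:contr}
Contracting all maximal polynomial tails defines a morphism from the stack of rigid covers to $\Hbar$, which is the identity on $\Hbar$.
\end{proposition}

\begin{proof}
First consider a single rigid cover. By Lemma~\ref{lm:tails}(2), the contracted cover has no polynomial tail. By rigidity every polynomial tail contains a point of $B$, so its point of attachment is still special after the contraction. Thus the contracted cover is minimal.

Now consider a family over $S$, and work \'etale locally near a point $s\in S$. Choose disjoint sections of $P\to S$ avoiding the special points, such that three of them pass through each component of $P_s$ that is not contained in a polynomial tail, and none through the other components.

We claim that in every nearby fiber the components without a section are exactly those contained in a polynomial tail. A polynomial tail of a nearby fiber specializes to a polynomial tail by Lemma~\ref{lm:tails}(3), so it carries no section. Conversely, a component without a section specializes into a maximal polynomial tail of $P_s$. The node joining this component to the root then specializes to a node of that tail, or to its node of attachment. By parts (1) and (3) of the lemma, it cuts off a polynomial tail. This proves the claim.

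After a further \'etale base change, the preimages of the chosen sections are disjoint sections of $X$. Let
\[
c_P:P\to P',\qquad c_X:X\to X'
\]
be the stabilizations with respect to these auxiliary sections only. By the claim they contract exactly the polynomial tails and their preimages. The images of the contracted curves are smooth points of the fibers. We have $(c_X)_*\calO_X=\calO_{X'}$, and $c_P\circ f$ is constant on the fibers of $c_X$. So $f$ descends to a finite map $f':X'\to P'$.

Near the images of the contracted curves, $X'$ and $P'$ are smooth over $S$, and hence $f'$ is flat there. Away from these images $c_P$ and $c_X$ are isomorphisms, and we keep the given stack structures. The marked points stay disjoint, because each contracted tree carries at most one of them. Nothing changes over the $y_j$. In the parametrized case $q$ descends to $P'$. We thus obtain a family of minimal covers.

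The maps $c_P$ and $c_X$ are determined by the curves they contract. So the construction is independent of the auxiliary sections, commutes with base change, and glues.
\end{proof}

\subsection*{One-parameter families}
Let $\calA\subseteq\mathfrak C$ be the open substack of rigid covers for which $B$ is reduced. These are the twisted admissible covers of \cite{ACV}, except that we put no stack structure at the smooth special points and do not order $B$.

By \cite{ACV} the stack $\calA$ is proper. Explicitly, let $K$ be the fraction field of a discrete valuation ring and take a $K$-point of $\calH^\circ$. After a finite extension of $K$, the divisor $B$ is a sum of rational points. The target, marked by $B$ and the $y_j$, has a stable model $\widetilde P$, where in the parametrized case stability is that of the map to $Y$. After a further extension, the normalization $\widetilde X$ of $\widetilde P$ in the function field of $X$ underlies a family in $\calA$. We call it the {\em admissible model}.

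\begin{proposition}\label{prop:unique}
Consider a family of minimal covers over a discrete valuation ring, with generic fiber in $\calH^\circ$. After a finite base change, it is the contraction of the admissible model of its generic fiber.
\end{proposition}

\begin{proof}
We may assume that the admissible model exists and that $B$ is a sum of sections. These sections avoid the nodes and the $y_j$. Suppose several of them meet at a point of the special fiber. Let $t$ be a uniformizer, let $z$ be a local equation of one of these sections, and let $k$ be the smallest order of contact between two of them. Blowing up the ideal $(z,t^k)$ attaches a rational curve on which the sections have at least two distinct limits. We repeat this until all sections are disjoint.

The original cover is rigid, so the resulting model is stable and equals $\widetilde P$. Thus there is a morphism $\widetilde P\to P$ contracting certain tails to points of $B$.

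The total space $X$ is normal, because it is a family of nodal curves with smooth generic fiber. It is therefore the normalization of $P$ in its function field, and we get a birational morphism $\widetilde X\to X$ over $\widetilde P\to P$. Let $\widetilde P_e$ be a maximal contracted tail, with image $p$. The connected components of its preimage are the fibers of $\widetilde X\to X$ over the points of $f^{-1}(p)$.

These points are smooth points of the special fiber of $X$. So each such fiber meets the rest of the special fiber of $\widetilde X$ in exactly one point. The two special fibers have the same arithmetic genus, which forces all these fibers to have genus zero. Each contains at most one marked point, since the $x_i$ are disjoint on $X$. Hence $\widetilde P_e$ is polynomial.

If a maximal polynomial tail of $\widetilde P$ were not contracted, its image in $P$ would be a polynomial tail by Lemma~\ref{lm:tails}(2). This contradicts minimality. So $X\to P$ is the coarse contraction of the admissible model.

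It remains to see that the stack structures agree. By faithfulness, the chart of $\calP$ at a node is the normalization of the strictly local ring of $P$ in the Galois closure of the cover. So $\calP$ is determined by $P$ and the generic fiber. The same holds for $\calX$, which is the normalization of $\calP$ in the function field of $X$.
\end{proof}

\section{An ample line bundle}\label{sec:ample}

The {\em weight} of a node $e$ is the degree of $B+\sum y_j$ on the tail $P_e$. It is at most $w:=b+m$. For a rigid cover, all weights are positive and increase strictly as one moves towards the root.

On the smooth stack of coarse targets with a divisor $B$, the targets having a node of weight $k$ form a Cartier divisor. Let $\delta_k$ be the pullback of its class to $\Hbar$. In the rubber case, let $H$ be the class of the cotangent line of $P$ at $\infty$. In the parametrized case, let $H$ be the pullback of an ample class on $\Sym^bY$ under the map given by $q_*B$. For a positive integer $M$ we set
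\[
L:=M^{w+1}H-\sum_{k=1}^{w}M^k\delta_k .
\]
Rapidly growing coefficients are the usual way to polarize an iterated blowup. Here we check positivity directly.

Consider a family of minimal covers over a smooth connected projective variety $S$. After replacing $S$ by an alteration, we may assume that $B$ is a sum of sections and that the nodes of the generic target extend to sections. We then call the family {\em split}. Cutting along these nodes gives one family $P_v\to S$ for each component $v$ of the generic target.

If $v$ contains the root, we set $\psi_v:=H$ and $k_v:=w+1$. Otherwise we let $\psi_v$ be the cotangent class of $P_v$ at the node leading to the root, and $k_v$ the weight of that node. We call this node, or the section $\infty$, the {\em upper section} of $v$. The other special points of $v$ give its {\em lower sections}, which are generically distinct.

\begin{lemma}\label{lm:curves}
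If $M$ is large enough, then every split family of minimal covers over a smooth projective curve $S$ satisfies
\[
\deg\psi_v\geq0\quad\text{for all }v,\qquad\text{and}\qquad \deg L\geq\sum_v\deg\psi_v .
\]
\end{lemma}

\begin{proof}
The singular fibers of $P_v\to S$ have finitely many nodes. At such a node the surface has the equation $xy=t^\tau$, and we call $\tau$ its thickness. Let $\tau_v$ be the sum of these thicknesses. We claim that there is a constant $C$, independent of the family, such that
\begin{equation}\label{eq:bounds}
\deg\psi_v\geq0,\qquad \tau_v\leq C\deg\psi_v,\qquad \deg s^*\omega_{P_v/S}\geq-C\deg\psi_v
\end{equation}
for every lower section $s$ of $v$.

Suppose first that $v$ has an upper section. In each fiber of $P_v$, contract all components that do not meet it. This gives a $\PP^1$-bundle. The complement of the upper section is a torsor under the cotangent line at that section, whose class is $\psi_v$. The difference of two lower sections is thus a non-zero section of this line bundle. By rigidity there are at least two lower sections, so $\deg\psi_v\geq0$.

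Rigidity also shows that at least two lower sections lie beyond any node of a singular fiber of $P_v$. The difference of two lower sections vanishes to order at least the total thickness of the nodes that separate both of them from the upper section. Summing over all pairs gives $\tau_v\leq w^2\deg\psi_v$. In the $\PP^1$-bundle, the cotangent line along a lower section has degree $-\deg\psi_v$. Passing back to $P_v$ can only increase this degree. This proves \eqref{eq:bounds} for such $v$.

It remains to treat the root in the parametrized case. Here we use the contraction $P_v\to Y\times S$. Each lower section maps to a constant $y_j$ or to one of the $b$ coordinates of the map $S\to Y^b$ given by $B$. The number of coincidences of two lower sections, and the degree of $\omega_Y$ along one of them, are degrees of divisor classes from a fixed finite list on $Y^b$. In absolute value they are bounded by a fixed multiple of the degree of the ample class $H$. The rest of the argument is unchanged, and \eqref{eq:bounds} follows.

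We now apply the standard formula for the degree of a boundary divisor. A node of weight $k$ of the generic target contributes to $\deg\delta_k$ minus the sum of the degrees of its two cotangent lines. An isolated node of weight $k$ contributes its thickness. The isolated nodes of $P_v$, and the at most $w$ nodes among its lower sections, all have weight less than $k_v$. Grouping the contributions by $v$ and using \eqref{eq:bounds}, we get
\[
\deg L\ \geq\ \sum_v\big(M^{k_v}-(w+1)C\,M^{k_v-1}\big)\deg\psi_v .
\]
Any $M\geq(w+1)C+1$ therefore works.
\end{proof}

We fix such an $M$.

\begin{proposition}\label{prop:big}
Let $S$ be a smooth connected projective variety with a split family of minimal covers, such that $S\to\Hbar$ is generically finite onto its image. Then $L$ is nef and big on $S$.
\end{proposition}

\begin{proof}
Set $\Psi:=\sum_v\psi_v$. Every node of the generic target over $S$ persists over every curve in $S$. So the summands of $\Psi$ restrict to some of the summands that Lemma~\ref{lm:curves} attaches to a split cover of this curve. The lemma then shows that $\Psi$ and $L-\Psi$ are both nef.

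If $v$ has an upper section, the differences of its lower sections are sections of $\psi_v$. At a general point of $S$, their ratios determine the special points on $v$ up to an affine transformation. In the parametrized case, the sections of a multiple of $H$ determine the special points on the root. Together these data determine the coarse target and $B$. By Lemma~\ref{lm:alg} they determine the cover up to finitely many choices. Hence a multiple of $\Psi$ defines a generically finite rational map, and $\Psi$ is big. It follows that $L=\Psi+(L-\Psi)$ is nef and big.
\end{proof}

\section{The proof of the Main theorem}\label{sec:proof}

\begin{proof}[Proof of the Main theorem]
By Lemmas~\ref{lm:alg} and~\ref{lm:tails}, the stack $\Hbar$ is open in $\mathfrak C$ and is a Deligne--Mumford stack of finite type. Every cover with smooth target is minimal. In the rubber case this uses $b=2g-2+n>0$. So $\calH\subseteq\Hbar$, and Lemma~\ref{lm:dense} gives smoothness and part (2).

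The valuative criteria may be checked on families whose generic fiber lies in the dense open substack $\calH^\circ$. After a finite base change, such a generic fiber has an admissible model. Its contraction is a family of minimal covers by Proposition~\ref{prop:contr}. By Proposition~\ref{prop:unique} every extension to a family of minimal covers is this one, compatibly with the identification of the generic fibers. Thus $\Hbar$ is separated and proper.

Its coarse space is then a proper algebraic space, and a multiple of $L$ descends to it. Every irreducible closed subspace is the image of a generically finite map from a variety $S$ as in Proposition~\ref{prop:big}. Hence $L$ has positive top self-intersection on every such subspace. By the Nakai--Moishezon criterion for proper algebraic spaces \cite[Theorem 3.11]{Kol}, the class $L$ is ample. This proves part (1).

For part (3), the coarse source of a family of minimal covers is a family of pointed nodal curves. Stabilizing it gives a morphism $\Hbar\to\Mgnbar$. Since $\Hbar$ is proper and $\calH$ is dense, the image is the closure of $\DR_g(\mu)$. Let $\mathcal U\subseteq\Hbar$ be the preimage of $\Mgn$. The map $\calH\to\Mgn$ is a closed immersion and $\mathcal U\to\Mgn$ is separated. So the dense open immersion $\calH\to\mathcal U$ is proper, and $\mathcal U=\calH$.

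Part (4) follows by the same argument, with stabilization of maps in place of stabilization of curves.
\end{proof}

\section{Admissible covers versus minimal covers}\label{sec:adm}

We now describe how $\Hbar$ differs from the stack $\calA$ of twisted admissible covers.

\begin{proposition}\label{prop:compare}
Contraction of polynomial tails is a surjective birational morphism $\calA\to\Hbar$. It is an isomorphism over the locus where $B$ is reduced. Its fiber over a minimal cover has dimension
\[
\sum_{p\in P}\max(\mult_pB-2,\,0).
\]
\end{proposition}

\begin{proof}
The morphism exists by Proposition~\ref{prop:contr}. It is surjective because $\calA$ is proper and contains $\calH^\circ$. A polynomial tail of a cover in $\calA$ contains at least two points of $B$, so it contracts to a multiple point of $B$. This gives the second assertion.

A point of the fiber is obtained by attaching a polynomial tail at each point $p$ with $k:=\mult_pB\geq2$. The target of this tail is a stable rational curve marked by the node and by $k$ unordered points. Such curves depend on $k-2$ parameters, and each carries finitely many covers. The fiber is non-empty, and by Proposition~\ref{prop:smooth} every deformation of the attached tails lifts to the cover. The formula follows.
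\end{proof}

The boundary divisors of $\calA$ thus fall into three groups. Those whose tail is not polynomial correspond to the boundary divisors of $\Hbar$. Those with a polynomial tail of weight two map to divisors that meet $\calH$. Those with a polynomial tail of weight $k\geq3$ are contracted to loci of codimension $k-1$ that meet $\calH$.

\section{Examples}\label{sec:ex}

In all examples we are in the rubber case and there are no free marked points.

\begin{example}[Two branch points collide]
Consider an irreducible tail that avoids $0$ and contains exactly two simple branch points, with monodromies $\sigma$ and $\sigma'$. If the transpositions are disjoint, the non-trivial part of the cover over the tail consists of two quadratic polynomials. If they share one letter, it is a cubic polynomial. In both cases the tail is polynomial, and the collision takes place without changing the target.

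If $\sigma=\sigma'$, the cover has a rational component with two points over the node. This tail is not polynomial. It gives a boundary divisor of $\Hbar$ along which the source acquires a node.
\end{example}

\begin{example}[An exceptional curve over the interior]
Let $g=0$ and $\mu=(1,1,1,1,-4)$. Then $\DR_0(\mu)=\mathcal M_{0,5}$ is the space of quartic polynomials with distinct ordered roots, and $b=3$. For $f(z)=z^4-1$ the divisor $B$ is a triple point. By Proposition~\ref{prop:compare}, the stack $\calA$ has a complete curve over this point of $\mathcal M_{0,5}$. Over the same point, $\Hbar\to\overline{\mathcal M}_{0,5}$ is an isomorphism.
\end{example}

\begin{example}[A modular curve]
For $g=1$ and $\mu=(2,-2)$ the locus $\DR_1(\mu)$ is the modular curve $Y_1(2)$, and $b=2$. There are two singular minimal covers. In the first, the node of the target separates $0$ from $\infty$, with one branch point on each side. In the second, both branch points lie on a tail that avoids $0$. In each case the source consists of two rational curves meeting twice. The marked points lie on different components in the first case and on the same component in the second. These covers are the two cusps of $X_1(2)$.
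\end{example}

\begin{example}[Dollar curves]
The locus $\DR_2(1,1,1,-3)$ has dimension five, and $b=6$. Its closure contains the dollar curves considered in \cite{Ben}, which are unions of two rational curves $X_1$ and $X_2$ meeting in three nodes.

In $\Hbar$ they appear over a target with two components. The map on $X_1$ is a cubic polynomial and carries two points of $B$. The map on $X_2$ has three simple zeros, has simple poles at the nodes, and carries four points of $B$. These covers depend on $1+3=4$ parameters, so they form a boundary divisor. When the two critical points on $X_1$ merge, the cover is still minimal, and no further node appears.
\end{example}

\end{document}
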